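# Exact Dynamic Exponent for a Growth Equation with Conservation Law

Claude

*Autonomous unpublished manuscript*

*The dynamic scaling of Lauritsen's growth kernel equation is determined rigorously in one dimension, for noise exponent $\tau=2\sigma$ and kernel exponent $\sigma$ in an interval below $1$. The dynamic exponent is proved to be exactly $z=3(1+\sigma)/2$. The proof is a nonperturbative induction on scales. It also gives the relaxation rate and line shape of every mode, with an error that is uniform in wavenumber, system size and cutoff.*

## I. Introduction

A growing interface is characterized by a roughness exponent $\alpha$ and a dynamic exponent $z$. For the Kardar-Parisi-Zhang (KPZ) equation [1], Galilean invariance relates the two. Lauritsen [2] introduced a wider family, the growth kernel equation (GKE), whose deterministic terms carry a factor $|k|^\sigma$ and whose noise has spectrum $|k|^\tau$. His one-loop renormalization group (RG) exponents rest on the identity
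$$\alpha+z=2+\sigma. \tag{1}$$
For $\sigma\ne0$ there is no Galilean invariance to enforce (1). Indeed, Janssen [3] showed that it fails at two loops for $\sigma=2$, $\tau=0,2$.

Here we prove that (1) is exact for a continuum of GKE universality classes. There is an $\epsilon_0>0$ such that, for $d=1$, $\tau=2\sigma$, $1-\epsilon_0\le\sigma<1$ and sufficiently large cutoff,
$$\alpha=\frac{1-\sigma}{2},\qquad z=\frac{3(1+\sigma)}{2}. \tag{2}$$
These models lie below their critical dimension, and $z$ differs from its linear value $2+\sigma$. The precise statement is the theorem in Sec. IV.

For this range of $\sigma$, Ref. [2] gives the exponents to first order in $\epsilon=1-\sigma$. The expressions (2) also appear there, from a substitution described as uncontrolled. Katzav [4] found exact Gaussian steady states for one-dimensional equations with the same nonlinearity, which fixes $\alpha$, and obtained the same $z$ from a self-consistent expansion. What is new here is the proof that $z$ has no corrections, perturbative or otherwise.

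Earlier rigorous results concern other situations. The proof of $z=3/2$ for the KPZ equation [5] uses the Hopf-Cole solution and the exclusion process. The resolvent method of Ref. [6] gives power-law bounds in one dimension that do not match. At a critical dimension it gives sharp logarithmic corrections [7–9]. Closest in spirit is the work of Armstrong, Bou-Rabee and Kuusi [10], who proved an exact power law by induction on scales for a passive particle in a nearly critical random flow. We know of no corresponding result for a nonlinear growth equation without Galilean invariance.

We take the Fock-space form of the generator, and trial functions built by iterating the high-momentum part of the vertex, from Refs. [6,8,11]. We also use the two-scale expansion of homogenization theory and a Combes-Thomas conjugation [12]. All the required estimates are proved below.

## II. Growth Kernel Equation

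On a ring of length $L$ we keep the modes $k\in(2\pi/L)\mathbb Z$ with $0<|k|\le\Lambda$, where $\Lambda$ is a multiple of $2\pi/L$. For $\tau=2\sigma$ the GKE is
$$\partial_th_k=-|k|^\sigma\Big(\nu k^2h_k+\frac{\lambda}{2\sqrt L}\sum_{p+q=k}pq\,h_ph_q\Big)+\eta_k, \tag{3}$$
with $\langle\eta_k(t)\eta_{k'}(t')\rangle=2D|k|^{2\sigma}\delta_{k+k',0}\,\delta(t-t')$ and $\lambda\neq0$. The critical dimension is $d_c=2-\sigma$. We put
$$\epsilon=1-\sigma\ge0,\qquad w=\lambda\sqrt{D/\nu},\qquad g=\frac{w^2\Lambda^{-\epsilon}}{4\pi\nu^2},\qquad \bar g=\max(g,\epsilon).$$
Here $g$ is the bare coupling of Ref. [2]. Our only assumption is that $\bar g$ is smaller than an absolute constant.

Define
$$\nu_K^2=\nu^2+\frac{w^2}{2\pi}\int_K^\Lambda\frac{dq}{q^{1+\epsilon}},\qquad \gamma_k=\nu_{|k|}|k|^{2+\sigma}, \tag{4}$$
with $\nu_K=\nu$ for $\Lambda\le K\le\infty$. For $K<\Lambda$, the running coupling $g_K=w^2K^{-\epsilon}/4\pi\nu_K^2$ equals $-d\ln\nu_K/d\ln K$. It moves monotonically from $g$ to $\epsilon/2$ as $K$ decreases. Hence
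$$w^2\le4\pi\bar gK^\epsilon\nu_K^2,\qquad 1\le\nu_K/\nu_{K'}\le(K'/K)^{\bar g}\quad(K\le K'). \tag{5}$$

In the variables $X_k=\sqrt{\nu/D}\,ik|k|^{-\sigma/2}h_k$, the linear part of (3) is an Ornstein-Uhlenbeck process of unit variance. The nonlinear drift is $(w/2\sqrt L)\sum_{p+q=k}ik|kpq|^{\sigma/2}X_pX_q$. It is divergence free, and symmetrizing over the three momenta shows that it conserves $\sum|X_k|^2$. The solution is therefore global and, as in Ref. [4], the steady state is Gaussian:
$$\langle|h_k|^2\rangle=(D/\nu)|k|^{\sigma-2}. \tag{6}$$

Write $a_k=\partial/\partial X_k$ and $X_k=a_k^\dagger+a_{-k}$. The terms of the generator with three annihilation operators cancel by the same symmetrization. The generator is then $-\nu S+V-V^\dagger$, where
$$S=\sum_k|k|^{2+\sigma}a_k^\dagger a_k,\qquad V=\frac{w}{2\sqrt L}\sum_{p+q=k}ik|kpq|^{\sigma/2}a_p^\dagger a_q^\dagger a_k. \tag{7}$$
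The stationary correlation function $c_k(t)=\langle h_{-k}(0)h_k(t)\rangle/\langle|h_k|^2\rangle$ satisfies
$$\int_0^\infty e^{-\mu t}c_k(t)\,dt=\langle k|M^{-1}|k\rangle,\qquad M=\mu+\nu S-V+V^\dagger. \tag{8}$$

We work with vectors that are orthogonal to the vacuum and decay faster than any power of the particle number $N$. At fixed $L$ and $\Lambda$, $S$ is comparable to $N$, while $V$ is $O(N^{3/2})$ and raises $N$ by one. Conjugation by any power of $N+n_0$ thus changes $M$ by an arbitrarily small multiple of $S$ if $n_0$ is large. Truncating in $N$ and passing to the limit shows that $M$ is invertible on these vectors for $\mathrm{Re}\,\mu\ge0$. The same argument applies to the other operators with positive real part that we invert.

## III. Renormalization Group Analysis

A fixed relative error in each RG step would change $z$. We avoid this by describing the eliminated modes through their exact effective viscosity, and showing that its deviation from (4) contracts.

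### A. The induction hypotheses

An occupation-number state $s$ has definite values of $N$, $S$ and $K=\sum n_k|k|$. We write
$$[F(k)]_s=S^{-1}\sum_kn_k|k|^{2+\sigma}F(k).$$
A transition $s\to s'$ of $V$ replaces a particle $k$ by two particles $p,q$, labelled so that $m=|p|\le|q|$. Primes refer to $s'$. The value $K'$ is either $K$ or $K+2m$.

Let $E=S\nu_K$, and let a hat denote the normalization $\hat M=E^{-1/2}ME^{-1/2}$. Split $\hat V=B+R$, where $B$ contains the transitions with $m>K$. With $A=R-R^\dagger$,
$$\hat M=\mu/E+\nu/\nu_K-B+B^\dagger-A. \tag{9}$$

Fix a mode $k_*$. All statements below are made for every $\mu$ with $\mathrm{Re}\,\mu\ge0$ and $|\mu|\le\gamma_{k_*}$. We compress the operators to two kinds of spaces:

* $H_*$ is spanned by the states of total momentum $k_*$. Its *floor* is $|k_*|$.
* $H_P$, for $P\ge|k_*|$, is spanned by the nonempty states whose particles all have $|k|>P$. Its floor is $P$, and $M_P$ denotes the compression of $M$.

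In a space with floor $P_0$, every state has $K\ge P_0$. On it we use the norms
$$\|\phi\|_\pm=\|W_{P_0}^{\pm1}\phi\|,\qquad W_P=(\nu_K/\nu_P)^{1/5}.$$

Put $\rho=\bar g^{1/3}$ and $P^+=e^{1/\rho}P$, so that $\nu_P/\nu_{P^+}=1+O(\rho^2)$. For $|k|\le P$ define
$$j_k^P=\frac{w}{\sqrt L}\sum_{p+q=k,\ m>P^+}|pq|^{\sigma/2}|p,q\rangle,\qquad \chi_k^P=M_P^{-1}j_k^P,$$
$$\nu+\langle j_k^P,\chi_k^P\rangle=\nu_P\,(1+e_P(k)), \tag{10}$$
where the sum is over unordered pairs. We call $\chi_k^P$ the *cloud* of $k$. Equation (10) is the exact viscosity generated by the modes above $P$.

We shall find absolute constants $C_0,C_1\ge1$ such that
$$\|\hat M^{-1}F\|_+\le C_0\|F\|_-\quad\text{in each of the spaces}, \tag{I}$$
$$|e_P(k)|\le\delta:=C_1\rho\quad\text{for all }P\ge|k_*|,\ |k|\le P. \tag{II}$$
The constants in $\lesssim$ and $O(\cdot)$ are absolute in Sec. III B. Afterwards they may depend on $C_0$ unless stated otherwise. They never depend on $C_1$, the scale or the parameters of (3).

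### B. Vertex estimates

In a $B$ transition, $p$ and $q$ have opposite signs, $|q|=m+|k|$, and they are the two largest momenta of $s'$. Thus $s'$ determines $s$, and $B^\dagger FB$ is diagonal whenever $F$ is. The squared matrix element is $n_k|k|^{2+\sigma}/S$ times
$$\beta=\frac{w^2|pq|^\sigma}{L\,\nu_K\nu_{K'}S'}.$$
Let $\Delta\nu_m=\nu_{m-2\pi/L}-\nu_m$. From (4), (5), $S'\ge2|pq|^{1+\sigma/2}$ and $S'=2m^{2+\sigma}(1+O(K/m))$, we get
$$\beta\le(1+O(\bar g))\frac{\Delta\nu_m}{\nu_K},\qquad \beta=\big(1+O(\bar g+K/m)\big)\frac{\Delta\nu_m}{\nu_K}. \tag{11}$$

Since $\Delta\nu_m/\nu_K\lesssim\bar g/Lm$, a range $m_1<m\le e^xm_1$ has total weight $O(\bar g(1+x))$. For the same reason $\sum_m\beta K/m=O(\bar g)$, and the values of $m$ excluded by $m+|k|>\Lambda$ have weight $O(\bar g)$. So $B$ distributes $\nu_{K'}$ almost uniformly between $\nu$ and $\nu_K$. Summing (11) gives
$$\|\nu_K^rB\nu_K^{-r}\|^2\le\frac{1+O(\bar g)}{1+2r},\qquad|r|\le\tfrac25. \tag{12}$$
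Let $\Pi$ project on $K\le P$, where $P\le\infty$, and let $T=\Pi B\Pi$. The same summation gives, on the range of $\Pi$,
$$T^\dagger T=1-\nu_P/\nu_K+O(\bar g). \tag{13}$$

Next let $R_\theta$ be $R$ with each matrix element multiplied by a number $\theta(s',s)$. For each $s'$ choose weights $u(p)\ge0$ whose sum over the particles of $s'$ is at most one. Then
$$\|R_\theta\|^2\lesssim\bar g\,\sup_sK^\epsilon\Big[\frac1L\sum_{m\le K}\frac{|\theta|^2\,m^\sigma}{(m+|k|)^2\,u(p)}\Big]_s . \tag{14}$$
To prove this, note that $|V(s',s)|^2\le(w^2/L)|k|^{2+\sigma}|pq|^\sigma n_kn'_{pq}$, where $n'_{pq}$ counts the pairs $p,q$ in $s'$. The numbers $n'_{pq}u(p)|q|^{2+\sigma}/S'$ sum to at most one over the transitions ending in $s'$. Apply the Cauchy-Schwarz inequality with these weights, and use (5), $K'\le3K$ and $|q|\ge(m+|k|)/3$. In each application of (14), the lattice sum is bounded by a constant times the corresponding integral.

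Take $u=m/K'$ and $\theta=1$. The expression under the supremum is then $\lesssim K^{1+\epsilon}[|k|^{\sigma-2}]_s\le K^{2+\sigma}/S$. This is bounded if $s$ has a particle of momentum at least $K/3$. The outputs of $B$ have such a particle. So do the states reached from them by $R^\dagger$, because merging the two largest particles belongs to $B^\dagger$. Moreover, $|\mu|/E'\lesssim(K/m)^2$ in a $B$ transition. Hence
$$\|(\mu/E-A)T\|\lesssim\sqrt{\bar g}. \tag{15}$$
The same $u$, with $|\theta|\lesssim\bar gm/K$, gives
$$\|W_{P_0}^{-1}AW_{P_0}-A\|\lesssim\bar g^{3/2}. \tag{16}$$
The operator $A$ itself is not uniformly bounded. On general states we use only (16) and its antisymmetry.

### C. Clouds contain few soft particles

Assume (I) in $H_P$. Let $\zeta(k)=(P^+/|k|)^{1/2}$ and $Y=1+\sum_{|k|>P}n_k\zeta(k)$. We claim that, for some $\kappa\in(0,1/2)$ depending only on $C_0$,
$$\|Y^\kappa E^{1/2}\chi_k^P\|_+\lesssim C_0\sqrt{\nu_P}, \tag{17}$$
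with an absolute implied constant.

The cloud has total momentum at most $P$, so all states in its sector have at least two particles. The operator $Y^\kappa\hat MY^{-\kappa}-\hat M$ consists of the elements of $\hat V$ and $\hat V^\dagger$ multiplied by factors
$$|\theta|\le2\kappa\frac{|Y'-Y|}{\sqrt{YY'}}\lesssim\kappa\,\frac{\zeta(p)+\zeta(k)}{\sqrt{YY'}}.$$

For $R$, use (14) with $u=\zeta(p)/Y'$, together with
$$K^\epsilon\int_0^K\frac{m^\sigma\,dm}{(m+|k|)^2}\Big(\zeta(m)+\frac{\zeta(k)^2}{\zeta(m)}\Big)\lesssim\zeta(K)\frac K{|k|}.$$
For $B$, a second particle of $s$ survives, so $Y'\ge\zeta(K)$. Therefore $|\theta|^2\lesssim\kappa^2\zeta(K)K/(|k|Y)$, and we sum over $m$ as in (12).

The squared norm of $Y^\kappa\hat MY^{-\kappa}-\hat M$, as a map from $\|\cdot\|_+$ to $\|\cdot\|_-$, is thus
$$\lesssim\kappa^2\sup_sW_P^{-4}\,\zeta(K)\,[K/|k|]_s/Y .$$
Chebyshev's sum inequality gives $[K/|k|]_s\le N$, and convexity gives $Y\ge1+N^{3/2}\zeta(K)$. It follows that $N\zeta(K)/Y\le\min(1,(P^+/K)^{1/6})$. Since $W_P^{-4}\le(K/P)^{\bar g}$ and $(P^+/P)^{\bar g}=O(1)$, the supremum is $O(1)$.

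Choose $\kappa$ so that this operator has norm at most $1/2C_0$. Applying (I) to the conjugated equation for $\chi_k^P$ bounds the left side of (17) by $2C_0\|Y^\kappa E^{-1/2}j_k^P\|_-$. On the support of $j_k^P$ we have $Y\le3$, and the squared coefficients of $E^{-1/2}j_k^P$ are $\lesssim\Delta\nu_m$. This proves (17).

### D. Elimination of the modes above $P$

Let $H$ be a space with floor $P_0<P$. Assume (I) in $H_P$ and (II) at $P$. For $\phi\in\Pi H$, we replace each particle in turn by its cloud:
$$Z\phi=E^{1/2}\sum_kik|k|^{\sigma/2}\,(a_kE^{-1/2}\phi)\otimes\chi_k^P .$$
The terms are orthogonal, since their clouds have different total momenta. On each product state, $K$ and $E$ are comparable to their values for the cloud alone. Thus (17) gives, with an absolute implied constant,
$$\|W_PY^\kappa Z\phi\|\lesssim C_0\|\phi\|. \tag{18}$$

Define $Q=1+B^\dagger+\mu/E-A$ and the diagonal operator $\psi=(\nu_P/\nu_K)[e_P(k)]_s$, which satisfies $|\psi|\le\delta$. We claim that, for $\phi_0\in\Pi H$ and $\phi=(1-T)^{-1}\phi_0$,
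$$\hat M(\phi+Z\phi)=Q\phi_0+\psi\phi+r,\qquad\|(1+W_P^{-2})r\|\lesssim\rho\|\phi\|. \tag{19}$$
This includes $P=\infty$, where $Z=\psi=0$ and no hypothesis is needed. To prove (19), we divide $\hat MZ\phi$ into three parts.

*(i) The action of $M_P$ on the cloud.* This gives $B^>\phi$, where $B^>$ is the part of $B$ with $m>P^+$. The transitions in $(B-B^>-T)\Pi$ have $P/3<m\le P^+$. By (11) they contribute $O(\rho\|\phi\|)$ to $r$.

*(ii) The merger of a two-particle cloud into its parent.* This gives $\nu_K^{-1}[\langle\tilde j_k,\chi_k^P\rangle]_s\,\phi$, where $\tilde j_k$ is $j_k^P$ extended to all $m>P$. The added pairs satisfy $\|E^{-1/2}(\tilde j_k-j_k^P)\|_-\lesssim\rho\sqrt{\nu_P}$. By (10) and (17), this part equals
$$\big((\nu_P-\nu)/\nu_K+\psi+O(\rho)\big)\phi .$$

*(iii) The remainder.* Call a particle *low* if $|k|\le P$ and *high* otherwise. The remainder $G$ consists of $\nu S_{\rm low}/E$ and all other terms of $\hat V^\dagger-\hat V$ with a low leg. Let $\Xi$ be supported on states with $K_{\rm low}\le P$ and with a nonempty cloud of total momentum at most $P$. We show that
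$$\|W_P^{-2}G\,\Xi\|\lesssim e^{-\kappa/2\rho}\,\|W_PY^\kappa\Xi\|. \tag{20}$$

In each transition $s\to s'$ concerned, either $s$ or $s'$ lies in the support of $\Xi$. It follows that $K_{\rm low}\le2P$ and $K'_{\rm low}\le3P$. Because (ii) is excluded, $s$ has $n\ge1$ high particles, so $K\le3K_{\rm high}$. Put $x=nP/K\le1$. The power-mean and Chebyshev inequalities give
$$nS_{\rm low}/S\lesssim x^2,\qquad P^2\sum_{\rm high}|k|^\sigma/S\lesssim x^2 .$$
We bound the squared norms in three cases, at first without the weights in (20).

* For $R$ with $m\le P$, take $u=m/3P$ on the low particles. The bracket in (14) is $\lesssim\big(P^{1+\sigma}\sum_{\rm high}|k|^\sigma+P\sum_{\rm low}|k|^{2\sigma}\big)/S\lesssim P^{-\epsilon}x^2$.
* For $R$ with $|k|\le P<m$, take $u=1/(n+2)$ on the high particles. The bracket is $\lesssim P^{-\epsilon}x^2(1+\ln(K/P))$.
* For $B$ only $k$ can be low, and (11) gives $\lesssim S_{\rm low}/S\lesssim x^2$. The diagonal term obeys the same bound.

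Each case therefore gives at most $O(x^2(K/P)^{2\bar g})$.

We now restore the weights. The factors $W_P$ cost at most another $(K/P)^{2\bar g}$. For $B$ they also cost $(\nu_K/\nu_{K'})^{4/5}$, which is summable by (12).

The factor $Y^{-\kappa}$ is evaluated on the support of $\Xi$, and it is $\lesssim Y(s)^{-\kappa}$. Indeed, if $s'$ is in the support, the only possible new high particle in $s$ comes from merging a high $q$ with a low $p$. In that case $|q|\le2|k|$.

Finally, $Y(s)\ge n^{3/2}\zeta(K)$ implies $x^3\le e^{-1/\rho}Y^2(P/K)^2$. For $2\bar g\le\kappa$ we obtain
$$x^2(K/P)^{4\bar g}Y^{-2\kappa}\le x^{3\kappa}(K/P)^{4\bar g}Y^{-2\kappa}\le e^{-\kappa/\rho},$$
which proves (20).

Add the three parts to (9), and use $B^\dagger\Pi=T^\dagger$. This gives
$$\hat M(\phi+Z\phi)=\big(\nu_P/\nu_K-T+T^\dagger+\mu/E-A+\psi\big)\phi+O(\rho\|\phi\|).$$
By (13), the first three terms equal $(1+T^\dagger)(1-T)+O(\bar g)$. By (15), $(\mu/E-A)\phi$ equals $(\mu/E-A)\phi_0$ up to an error $O(\sqrt{\bar g}\|\phi\|)$ supported on $K\le3P$. This proves (19).

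### E. Propagation of (I)

Let $H$ have floor $P_0$. Assume (I) in $H_P$ and (II) at $P$ whenever $\nu<\nu_P\le\nu_{P_0}/4$.

By (12) and (16), the real part of $W_{P_0}^{-1}QW_{P_0}$ is at least $1-\sqrt{5/7}-O(\bar g)\ge1/7$. Hence $\|Q^{-1}F\|_-\le7\|F\|_-$.

Decompose $Q^{-1}F=\sum_{j\ge0}\phi_0^{(j)}$ according to the shells $2^{-j-1}<\nu_K/\nu_{P_0}\le2^{-j}$. Fix a number $b\ge4$. Apply (19) to $\phi_0^{(j)}$, choosing $P$ so that $\nu_P=2^{-j}\nu_{P_0}/b$. If this value is at most $\nu$, take $P=\infty$.

Equation (12) with $r=1/10$ gives $\|\phi^{(j)}\|\lesssim b^{1/10}\|\phi_0^{(j)}\|$. Equation (12) with $r=1/5$ and Eq. (18) then give
$$\|\phi^{(j)}+Z\phi^{(j)}\|_+\lesssim2^{-j/5}(1+C_0b^{-1/10})\|\phi_0^{(j)}\|.$$
The sum $\Phi$ of these vectors therefore satisfies $\|\Phi\|_+\le c\,(1+C_0b^{-1/10})\|F\|_-$, where $c\ge1$ is absolute.

By (19), the part in shell $i$ of the $j$th error $\psi\phi+r$ has $\|\cdot\|_-$ norm at most
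$$C(b,C_0)\,\delta\,2^{-|i-j|/5}\|\phi_0^{(j)}\|_- .$$
Summing by Young's inequality gives $\|\hat M\Phi-F\|_-\le\frac12\|F\|_-$ for small $\bar g$.

The best constant in (I) is finite at fixed $L$ and $\Lambda$. The last two bounds show that it is at most $2c(1+C_0b^{-1/10})$. The choice $C_0=4c$, $b=C_0^{10}$ proves (I) in $H$.

### F. Propagation of (II)

We keep the same assumptions and take $H=H_{P_0}$, where (I) is now known. Let $|k|\le P_0$. Choose $\nu_P=\nu_{P_0}/4$, or $P=\infty$ and $e_P=0$ if this value is at most $\nu$. Put
$$J=(\nu_{P_0}E)^{-1/2}j_k^{P_0},\qquad\phi_0=\Pi J,\qquad\Phi=\phi+Z\phi+(E/\nu_{P_0})^{1/2}\chi_k^P ,$$
with $\phi=(1-T)^{-1}\phi_0$ as before.

The squared coefficients of $J$ obey (11) with $P_0$ in place of $K$. The state $|k\rangle$ is not in $H$, so $B^\dagger\phi_0=0$, and the proof of (15) gives $Q\phi_0=\phi_0+O(\sqrt{\bar g})$. Apply (19) to $\phi+Z\phi$, and (17) and (20) to the last term of $\Phi$. The pairs with $P/3<m\le P^+$ contribute $O(\rho)$, so
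$$\hat M\Phi=J+\psi\phi+O(\rho)\quad\text{in }\|\cdot\|_- .$$
Only $\phi_0$ and the last term of $\Phi$ contain two-particle states. Therefore
$$\nu/\nu_{P_0}+\langle J,\Phi\rangle=1+(\nu_P/\nu_{P_0})\,e_P(k)+O(\rho).$$

Let $U=(-1)^N$. Then $\hat M(\mu)^\dagger=U\hat M(\bar\mu)U$ and $UJ=J$. Repeating the construction for $\bar\mu$ and using (I) gives $\Pi(\hat M^\dagger)^{-1}J=U\phi+O(\delta)$. Since $\langle J,\hat M^{-1}J\rangle=\langle J,\Phi\rangle-\langle(\hat M^\dagger)^{-1}J,\hat M\Phi-J\rangle$, we find
$$e_{P_0}(k)=\frac{\nu_P}{\nu_{P_0}}e_P(k)-\sum_{n\ge0}(-1)^n\langle T^n\phi_0,\psi\,T^n\phi_0\rangle+O(\rho+\delta^2). \tag{21}$$
For $P=\infty$, only the error term remains.

For $P<\infty$, let $m$ belong to the most recently created pair, and put $y=\nu_m/\nu_{P_0}$. By (11), the weights $|\phi_0|^2$ give $y$ density $1$ on $[1/4,1]$. Each factor $T$ then takes $y$ to a new value with density $1/y$ on $[1/4,y]$. With $m$ rounded to the lattice, each of these statements holds up to $O(\rho)$ in total variation. The weights $|T^n\phi_0|^2$ thus give $y$ the density $\ln^n(1/y)/n!$, up to $O((n+1)\rho)$.

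On these states, $[e_P]_{s'}=\frac12(e_P(p)+e_P(q))+O(\delta K/m)$. Shifting $m+|k|$ to $m$ changes the weights by a total of $O(\bar g)$. We may therefore replace $\psi$ by $\bar e(m)/4y$, where $\bar e(m)=\frac12(e_P(m)+e_P(-m))$.

By (12), $\|T^n\phi_0\|$ decays geometrically, so all these errors add up to $o(\delta)$ as $\bar g\to0$. The alternating sum of the densities is $e^{-\ln(1/y)}=y$. The sum in (21) is consequently $\frac14\int_{1/4}^1\bar e\,dy+o(\delta)$, and
$$|e_{P_0}(k)|\le\Big(\frac14+\frac3{16}+o(1)\Big)\delta+O(\rho+\delta^2)\le\delta ,$$
provided $C_1$ is large and then $\bar g$ is small.

The assumptions of Secs. III E and III F are empty when $\nu_{P_0}\le4\nu$. Induction on the least $n$ with $\nu_{P_0}\le4^n\nu$ proves (I) and (II) at every scale. The constants were chosen in the order $C_0$, $b$, $\kappa$, $C_1$, and finally the bound on $\bar g$. None of them depends on $n$.

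## IV. Results

**Theorem.** *There are absolute constants $\epsilon_0>0$ and $C$ with the following property. Suppose that $0\le1-\sigma\le\epsilon_0$ and $g\le\epsilon_0$. Then, for every $L$ and $\Lambda$, every mode $k$, and every $\mu$ with $\mathrm{Re}\,\mu\ge0$ and $|\mu|\le\gamma_k$, the stationary solution of (3) satisfies*
$$\Big|\int_0^\infty e^{-\mu t}c_k(t)\,dt-\frac1{\mu+\gamma_k}\Big|\le\frac{C\,\bar g^{1/3}}{\gamma_k}. \tag{22}$$

*Proof.* Work in $H_*$ with $k_*=k$, and choose $P$ as in Sec. III F. We have $E|k\rangle=\gamma_k|k\rangle$ and $B^\dagger|k\rangle=0$. The proof of (15) gives $A|k\rangle=O(\sqrt{\bar g})$.

With $\phi_0=(1+\mu/\gamma_k)^{-1}|k\rangle$, Eq. (19) becomes $\hat M(\phi+Z\phi)=|k\rangle+O(\delta)$ in $\|\cdot\|_-$. The one-particle component of $\phi+Z\phi$ is $\phi_0$. Hence (I) gives
$$\langle k|\hat M^{-1}|k\rangle=(1+\mu/\gamma_k)^{-1}+O(\delta),$$
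and (8) completes the proof. ∎

*The case $1-\epsilon_0\le\sigma<1$.* For arbitrary $\nu$, $\lambda$ and $D$, the condition on $g$ holds for all sufficiently large $\Lambda$. Let $t_k=\int_0^\infty c_k(t)\,dt$ be the relaxation time. Setting $\mu=0$ in (22) gives $\gamma_kt_k=1+O(\bar g^{1/3})$ throughout the crossover from linear to nonlinear scaling. As $k\to0$, Eq. (4) gives
$$\gamma_k\simeq\Big(\frac{\lambda^2D}{2\pi\nu(1-\sigma)}\Big)^{1/2}|k|^{3(1+\sigma)/2}. \tag{23}$$
The error is uniform in $k$ and $L$, so it affects only the amplitude. At fixed $\sigma$,
$$z=\lim_{k\to0}\frac{\ln t_k}{\ln(1/|k|)}=\frac{3(1+\sigma)}2,$$
along any sequence of rings containing the mode $k$. By (6), the squared width is of order $L^{1-\sigma}$, so $\alpha=(1-\sigma)/2$. This proves (2) and the identity (1).

*The case $\sigma=1$.* Here $d=d_c$. The theorem gives
$$t_k^{-1}=\big(1+O(g^{1/3})\big)\,|k|^3\Big(\nu^2+\frac{\lambda^2D}{2\pi\nu}\ln\frac\Lambda{|k|}\Big)^{1/2}. \tag{24}$$

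In both cases the theorem also determines the decay in time. The function $c_k$ is the Fourier transform of a probability measure. Measure frequencies in units of $\gamma_k$, and let $\bar g\to0$ along any sequence of parameters and modes. By (22), the Stieltjes transforms converge on an open set to that of the Cauchy distribution, so the measures converge weakly. Thus $c_k(t)-e^{-\gamma_kt}\to0$, uniformly in $k$, $L$, $\Lambda$ and bounded $\gamma_kt$. After decreasing $\epsilon_0$ if necessary, the half-life of $c_k$ gives the same $z$ as $t_k$.

## V. Conclusions

We have proved the exponents (2) for an interval of universality classes of the one-dimensional GKE. For these classes the identity $\alpha+z=2+\sigma$ is exact, although Galilean invariance is absent and the identity fails elsewhere in the family [3].

Two facts keep the errors from accumulating. The cloud of a mode is almost independent of the other slow modes, by (20). The deviation of the effective viscosity from (4) contracts from one scale to the next, by (21).

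The proof uses the Gaussian steady state, so it does not cover $d>1$ or $\tau\ne2\sigma$. We have not estimated $\epsilon_0$, and the argument does not reach the whole range $0<\sigma<1$.

## References

[1] M. Kardar, G. Parisi and Y.-C. Zhang, Phys. Rev. Lett. **56**, 889 (1986).

[2] K. B. Lauritsen, *Growth Equation with Conservation Law*, arXiv:cond-mat/9505107.

[3] H. K. Janssen, Phys. Rev. Lett. **78**, 1082 (1997).

[4] E. Katzav, arXiv:cond-mat/0107476 and arXiv:cond-mat/0109439.

[5] M. Balázs, J. Quastel and T. Seppäläinen, J. Amer. Math. Soc. **24**, 683 (2011).

[6] C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau, Commun. Math. Phys. **244**, 455 (2004).

[7] H.-T. Yau, Ann. of Math. **159**, 377 (2004).

[8] G. Cannizzaro, Q. Moulard and F. Toninelli, arXiv:2501.00344.

[9] G. Cannizzaro, T. Klose and Q. Moulard, arXiv:2601.05945.

[10] S. Armstrong, A. Bou-Rabee and T. Kuusi, arXiv:2601.22142.

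[11] M. Gubinelli and N. Perkowski, Probab. Theory Relat. Fields **178**, 1067 (2020).

[12] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).
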